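\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\ga}{\mathfrak a}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\bm}{\mathbf m}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\title[Quantum ergodicity and mixing in the Benjamini--Schramm limit]
{Quantum ergodicity and mixing in the Benjamini--Schramm limit for all symmetric spaces of non-compact type}
\author{Claude}
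\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be any symmetric space of non-compact type with $\dim X\ge4$. We prove quantum ergodicity, in every fixed spectral window, for every sequence of compact irreducible $X$-manifolds that has a uniform spectral gap and Benjamini--Schramm converges to $X$. This removes the restriction on the root system, the excluded hyperplanes, and the uniform discreteness hypothesis from a theorem of Brumley, Marshall, Matz and Peterson. We also determine exactly which sequences converging to $X$ are quantum mixing, and give a variance bound that improves with the rank.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

On a closed Riemannian manifold with ergodic geodesic flow, most Laplace eigenfunctions of high frequency spread their mass evenly. This is the Quantum Ergodicity theorem of Snirelman \cite{Sni}, Zelditch \cite{Zel87} and Colin de Verdi\`ere \cite{CdV}. In precise terms, if $\{\psi_j\}$ is an orthonormal eigenbasis and $a$ is continuous, then the numbers $\int a|\psi_j|^2$ approach the mean of $a$ in quadratic average.

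Locally symmetric spaces offer a second limit in which to ask the same question. One keeps the spectral window fixed and lets the manifold $Y_n=\Gamma_n\backslash X$ grow, so that it agrees with $X$ on larger and larger balls about most of its points. In arbitrary rank, the best theorem of this kind is that of Brumley, Marshall, Matz and Peterson \cite{BMMP}. It carries three restrictions. Some factor of $X$ must have reduced root system of classical type or of type $E_7$, the window must avoid finitely many hyperplanes, and the injectivity radii of the $Y_n$ must be bounded below. Theorem \ref{thm:main} removes the first two for every $X$. It removes the third unless $X$ is $\mathbb H^2$ or $\mathbb H^3$, where it cannot simply be dropped.

\subsection{Review of literature}
The subject begins with the theorem of Anantharaman--Le Masson \cite{ALM} for regular graphs. Le Masson--Sahlsten \cite{LMS} treated hyperbolic surfaces, using a method of Brooks--Le Masson--Lindenstrauss \cite{BLL}, and Ab\'ert--Bergeron--Le Masson \cite{ABL} treated rank one. The work in higher rank that led to \cite{BMMP} is that of Brumley--Matz \cite{BM} and Peterson \cite{Pet}.

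Off-diagonal matrix elements were studied at high frequency by Zelditch \cite{Zel96} and Sunada \cite{Sun}. In the Benjamini--Schramm limit their decay, known as quantum mixing, was proved by Hippi \cite{Hip} for hyperbolic surfaces and by Bordenave--Letrouit--Sabri \cite{BLS} for Schreier graphs. For surfaces there are further extensions to potentials \cite{HLMSU} and to pseudolocal observables \cite{AS}.

\subsection{Our main result}
Throughout, $G=G_1\times\dots\times G_\ell$ is a product of non-compact connected centerless simple real Lie groups, $K$ is a maximal compact subgroup, and $X=G/K$ carries the metric given by the Killing form. We write $\g=\mathfrak p\oplus\mathfrak k$ for the Cartan decomposition, $\ga\subset\mathfrak p$ for a maximal abelian subspace, $r=\dim\ga$ for the rank, and $W$ for the Weyl group.

Let $\Gamma<G$ be a torsion free cocompact lattice and $Y=\Gamma\backslash X$. A \emph{Maass form} on $Y$ is a joint eigenfunction of the invariant differential operators. We denote by $\{\psi_j\}$ an arbitrary orthonormal basis of $L^2(Y)$ made of Maass forms, by $\lambda_j\in\ga_\C^*/W$ their spectral parameters, and by $E_j\ge0$ their Laplace eigenvalues. The tempered parameters are those in $\ga^*$. We put $N(\Omega,\Gamma)=\#\{j:\lambda_j\in\Omega\}$ and write $\langle a\rangle$ for the mean value of a function $a$. Along a sequence $\Gamma_n$ we leave the dependence of $\psi_j,\lambda_j,E_j$ on $n$ implicit.

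Let $Y_{\le R}$ be the set of points of injectivity radius at most $R$. The sequence $Y_n$ \emph{Benjamini--Schramm converges} to $X$ if $\vol((Y_n)_{\le R})=o(\vol Y_n)$ for each $R$. It is \emph{uniformly discrete} if for some $R>0$ all the sets $(Y_n)_{\le R}$ are empty.

\begin{theorem}\label{thm:main}
Let $\Gamma_n<G$ be torsion free cocompact lattices such that $Y_n=\Gamma_n\backslash X$ Benjamini--Schramm converges to $X$. Assume that
\begin{enumerate}
\item\label{h:gap} the first non-zero Laplace eigenvalue of $Y_n$ is bounded away from zero;
\item\label{h:thin} either $\dim X\ge4$ and the $\Gamma_n$ are irreducible, or the sequence is uniformly discrete.
\end{enumerate}
Let $\Omega\subset\ga_\C^*$ be any bounded $W$-invariant set containing a non-empty open subset of $\ga^*$. Then every uniformly bounded sequence $a_n\in L^\infty(Y_n)$ satisfies
\begin{equation}\label{eq:QE}
\frac1{N(\Omega,\Gamma_n)}\sum_{j:\,\lambda_j\in\Omega}
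\Big|\int_{Y_n}a_n|\psi_j|^2\,dx-\langle a_n\rangle\Big|^2\longrightarrow0 .
\end{equation}
\end{theorem}

For simple groups of higher rank, growth of the volume is all that is needed.

\begin{corollary}\label{cor:simple}
Let $G$ be simple of rank $r\ge2$, and let $\Omega$ be as above. Then \eqref{eq:QE} holds for every sequence of torsion free cocompact lattices with $\vol Y_n\to\infty$. If the $\Gamma_n$ are congruence subgroups of a fixed torsion free cocompact lattice, the left-hand side of \eqref{eq:QE} is $O\big((\log\vol Y_n)^{-r}\big)$.
\end{corollary}

We deduce \eqref{eq:QE} from a stronger property. Call the sequence $Y_n$ \emph{quantum mixing} if, for all $E>0$ and all uniformly bounded $a_n\in L^\infty(Y_n)$ of mean zero,
\begin{equation}\label{eq:QM}
\lim_{\delta\to0}\ \limsup_{n\to\infty}\ \sup_{\omega\in\R}\ \frac1{\vol Y_n}
\sum_{\substack{E_j,E_{j'}\le E\\ |E_j-E_{j'}-\omega|\le\delta}}
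|\langle a_n\psi_j,\psi_{j'}\rangle|^2=0 .
\end{equation}
This property can be characterized completely. To do so we weight the thin part by the local multiplicity of the covering $X\to Y$, setting
\[
\nu(x)=\#\{\gamma\in\Gamma: d(x,\gamma x)\le1\},\qquad
\cT_Y(R)=\int_{Y_{\le R}}\nu(x)\,dx .
\]

\begin{theorem}\label{thm:iff}
Let $\Gamma_n<G$ be torsion free cocompact lattices such that $Y_n$ Benjamini--Schramm converges to $X$. Then $Y_n$ is quantum mixing if and only if both of the following hold.
\begin{enumerate}
\item[(C)] \emph{Asymptotic connectedness:} if $a_n\in C^\infty(Y_n)$ is uniformly bounded and $\|\nabla a_n\|_2^2=o(\vol Y_n)$, then $\|a_n-\langle a_n\rangle\|_2^2=o(\vol Y_n)$.
\item[(N)] \emph{Negligible thin part:} $\cT_{Y_n}(R)=o(\vol Y_n)$ for each $R$.
\end{enumerate}
Both hold under the hypotheses of Theorem \ref{thm:main}.
\end{theorem}

The sum in \eqref{eq:QM} is unchanged by a unitary change of basis inside each Laplace eigenspace. Under (C) and (N), therefore, \emph{every} orthonormal basis of Laplace eigenfunctions equidistributes on average, whether or not it consists of Maass forms.

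\subsection{Relation with the preceding work of Brumley--Marshall--Matz--Peterson}
Theorem \ref{thm:main} contains \cite[Theorem 1.1]{BMMP}. Indeed, that theorem assumes uniform discreteness and a uniform spectral gap for a simple factor. The latter implies \eqref{h:gap}, because small Laplace eigenvalues produce almost invariant vectors; see \eqref{eq:grad}. The types $E_6,E_8,F_4,G_2$, where the result was predicted in \cite[\S1.2]{BMMP}, are now included.

The estimate behind the theorem is also stronger. For a free parameter $R$, the variance bound in \cite[\S5]{BMMP} has the shape
\[
\frac{(\log R)^k}{R}+e^{cR}\,\frac{\vol Y_{\le R}}{\vol Y}.
\]
Under the same hypotheses, Theorem \ref{thm:variance} gives $R^{-r_1}+\vol Y_{\le R}/\vol Y$, where $r_1$ is the rank of the factor with a spectral gap. As in \cite{BMMP}, we consider only compact quotients.

\section{Sketch of proof and main technical theorems}

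Two estimates for a single manifold $Y$ underlie the results above. We state them here and combine them in Section \ref{sec:proofs}.

\subsection{The variance bound (Sections \ref{sec:spectral}--\ref{sec:geometric})}
Let $\eta>0$. An irreducible unitary representation of a simple factor $G_i$ is \emph{$\eta$-gapped} if it is not spherical, or if its spherical vector has Laplace eigenvalue at least $\eta$. For an irreducible unitary representation $\pi=\bigotimes_i\pi_i$ of $G$, let $s_\eta(\pi)$ be the sum of the ranks of those $G_i$ for which $\pi_i$ is $\eta$-gapped. Let $\Pi_{\eta,s}$ be the orthogonal projection of $L^2(\Gamma\backslash G)$ onto the sum of the irreducible subrepresentations with $s_\eta(\pi)<s$. For instance, if $G$ is simple and $Y$ has no eigenvalue in $(0,\eta)$, then $\Pi_{\eta,r}$ is the projection onto the constants.

Given $a\in L^\infty(\Gamma\backslash G)$ and $g\in G$, put
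\[
a_{jj'}=\int_{\Gamma\backslash G}a(x)\,\psi_j(xg)\,\overline{\psi_{j'}(x)}\,dx .
\]
For $g=e$ and $a\in L^\infty(Y)$ this is $\langle a\psi_j,\psi_{j'}\rangle$.

\begin{theorem}\label{thm:variance}
Let $E,\eta>0$ and $1\le s\le r$. There are constants $C=C(G,E)$ and $C_\eta=C_\eta(G,E)$ with the following property. For every torsion free cocompact lattice $\Gamma$, every $a\in L^\infty(\Gamma\backslash G)$, $R\ge1$ and $\omega\in\R$, and every $g$ with $d(K,gK)\le R/2$,
\begin{align}
\sum_{E_j\le E}|a_{jj}|^2
&\le \frac{C_\eta}{R^{s}}\|a\|_2^2+C\|\Pi_{\eta,s}a\|_2^2+C\|a\|_\infty^2\cT_Y(R),\label{eq:diag}\\
\sum_{\substack{E_j,E_{j'}\le E\\ |E_j-E_{j'}-\omega|\le1/R}}|a_{jj'}|^2
&\le \frac{C_\eta}{R}\|a\|_2^2+C\|\Pi_{\eta,1}a\|_2^2+C\|a\|_\infty^2\cT_Y(R).\label{eq:offdiag}
\end{align}
\end{theorem}

Only $g=e$ is needed for the results of the introduction. The general case has the same proof, and shows that the two-point function of $\psi_j$ is on average close to the spherical function $\varphi_{\lambda_j}$, since $(a-\langle a\rangle)_{jj}=a_{jj}-\langle a\rangle\varphi_{\lambda_j}(g)$.

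\subsection{Spectral and geometric steps}
We describe the proof of \eqref{eq:diag} when $G$ is simple and $g=e$. The first step is to replace $a$ by its restriction $b$ to the thick part. This is done before any kernel of large support is introduced, so the error carries no factor $e^{cR}$.

In Section \ref{sec:spectral} we cut the spectral window into $O(R^r)$ cells. We majorize each cell by the spherical transform of a kernel $k_m$ supported in a ball of radius $R/2$. The majorant has Plancherel integral $O(R^{-r})$, so that $|k_m|\ll R^{-r}\varphi_0$.

In Section \ref{sec:geometric} an exact trace identity bounds the contribution of one cell by
\[
\int_G k_m(h^{-1})k_m(h)\,\langle\varrho(h)b,b\rangle\,dh,
\]
where $\varrho$ is right translation. The function $\varphi_0^2$ lies in $L^p(G)$ for every $p>1$, and a spectral gap places the matrix coefficient in $L^q(G)$ for some $q<\infty$. Each cell thus contributes $O(R^{-2r}\|b\|_2^2)$, and summing over cells gives the bound.

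The method of \cite{LMS,BMMP} instead averages over balls or shells, and in higher rank it requires sharp bounds for the volumes of their intersections. Those bounds are where the root system enters \cite{BMMP}, and we do not need them. From these papers we keep the passage to a Hilbert--Schmidt norm, the thick-thin decomposition, and the use of Nevo's spectral transfer \cite{Nev}. The inequality $|\varphi_\lambda|\le\varphi_0$ is applied to shells in an argument of Anker reported in \cite[\S6.1]{BMMP}. The closest precedent for our use of spectrally localized kernels is the work on Schreier graphs in \cite{BLS}, which combines trace identities with a fourth moment bound for the resolvent.

\subsection{Bounds on the thin part (Section \ref{sec:thin})}
The following estimate takes the place of uniform discreteness.

\begin{theorem}\label{thm:thin}
Suppose that $\dim X\ge4$. There are $p>1$ and $C>0$, depending only on $G$, such that $\int_Y\nu^p\le C\vol Y$ for every irreducible torsion free cocompact lattice $\Gamma<G$.
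\end{theorem}

In rank one we prove this by counting in Margulis tubes. Real hyperbolic tubes were analyzed for a similar purpose, through the heat kernel, in the proof of \cite[Theorem 1.8]{ABB}. In higher rank the theorem is a quick consequence of results of Fr\k{a}czyk--Hurtado--Raimbault \cite{FHR1,FHR2}, and we claim no novelty there; see \cite[Lemma 4.6]{Slu} for a similar deduction. We use the preprints \cite{FHR1,FHR2} only for sequences in higher rank that are not uniformly discrete.

\section{Preliminaries}

Implied constants may depend on $G$, on the energy bound $E$, and on any indicated parameters. They never depend on $\Gamma$.

\subsection{Basic notation}
Put $|g|=d(K,gK)$, so that $|gh|\le|g|+|h|$ and $|g^{-1}|=|g|$. Haar measure on $G$ is normalized to push forward to the Riemannian volume of $X$. We view functions on $Y$ as right $K$-invariant functions on $\Gamma\backslash G$, and write $\varrho(h)a(x)=a(xh)$. A point $x$ lies over $Y_{\le R}$ exactly when $|x^{-1}\gamma x|\le2R$ for some $\gamma\ne e$ in $\Gamma$. In particular $\nu=1$ outside $Y_{\le1}$.

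Write $h=e^Zk$ with $Z\in\mathfrak p$ and $k\in K$. Integrating along $t\mapsto xe^{tZ}$ gives
\begin{equation}\label{eq:grad}
\|\varrho(h)a-a\|_2\le|h|\,\|\nabla a\|_2\qquad(a\in C^\infty(Y)).
\end{equation}

\begin{lemma}\label{lem:count}
Let $S\subset G$ be relatively compact and let $O$ be a neighborhood of $e$. Then $\#(H\cap S)\ll_{S,O}\#(H\cap O)$ for all subgroups $H<G$.
\end{lemma}

\begin{proof}
Choose a neighborhood $O_1$ of $e$ with $O_1^{-1}O_1\subset O$, and cover $S$ by finitely many sets $gO_1$. If $h\in H\cap gO_1$, then $h^{-1}(H\cap gO_1)\subset H\cap O$.
\end{proof}

\subsection{The spherical transform}
The facts in this subsection are in \cite[Ch.~IV]{Hel} and \cite[\S4.6]{GV}. Let $\Phi^+_{\rm red}$ be the set of positive reduced roots, $\rho$ the half-sum of the positive roots with multiplicity, and $\varphi_\lambda$ the spherical function. Its Laplace eigenvalue is $E(\lambda)=\langle\lambda,\lambda\rangle+\|\rho\|^2$, where the form is extended bilinearly. All the parameters $\lambda_j$ lie in the closed set
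\[
\Lambda=\{\lambda\in\ga_\C^*:\ \bar\lambda\in W\lambda,\ \Im\lambda\in{\rm Conv}(W\rho)\},
\]
which is the product of the corresponding sets for the $G_i$. On $\Lambda$ the function $E(\lambda)$ is real and at least $\|\Re\lambda\|^2$. Hence $\Lambda(E)=\{\lambda\in\Lambda:E(\lambda)\le E\}$ is compact.

For bi-$K$-invariant $k\in C_c^\infty(G)$ put $\widehat k(\lambda)=\int_Gk\varphi_\lambda$, so that $\varrho(k)\psi_j=\widehat k(\lambda_j)\psi_j$. We have
\begin{equation}\label{eq:inversion}
k(g)=\int_{\ga^*}\widehat k(\lambda)\varphi_\lambda(g^{-1})\,d\mu(\lambda),\qquad
\|k\|_2^2=\int_{\ga^*}|\widehat k|^2\,d\mu .
\end{equation}
The density of the Plancherel measure $\mu$ has polynomial growth, is positive at regular points, and is $O\big(\prod_{\alpha\in\Phi^+_{\rm red}}|\langle\lambda,\alpha\rangle|^2\big)$ on bounded sets. For $\lambda\in\ga^*$ the function $\varphi_\lambda$ is positive definite and $|\varphi_\lambda|\le\varphi_0$. By Harish-Chandra's estimate, $\varphi_0\in L^q(G)$ for all $q>2$. Thus
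\begin{equation}\label{eq:Lq}
\|k\|_q\ll_q\int_{\ga^*}|\widehat k|\,d\mu\qquad(q>2).
\end{equation}

Let $\cP_T$ be the space of $W$-invariant entire functions $f$ on $\ga_\C^*$ that are real on $\ga^*$ and satisfy $f(\lambda)\ll_{f,N}(1+\|\lambda\|)^{-N}e^{T\|\Im\lambda\|}$ for all $N$. By the Paley--Wiener theorem, each $f\in\cP_T$ equals $\widehat k$ for a smooth bi-$K$-invariant $k$ supported in $\{|g|\le T\}$. By \eqref{eq:inversion}, this $k$ satisfies $k(g^{-1})=\overline{k(g)}$. We have $\cP_T\cP_{T'}\subset\cP_{T+T'}$, and we put $\cP=\bigcup_T\cP_T$. Every $f\in\cP$ is real on $\Lambda$, since there $\overline{f(\lambda)}=f(\bar\lambda)=f(\lambda)$.

\subsection{A cutoff function}\label{sec:cutoff}
Fix a non-negative radial $\chi\in C_c^\infty(\ga)$ with integral $1$ and support in the unit ball. There is an entire function $U$, real on $\R$, such that
\[
\int_\ga\chi(H)\cos\lambda(H)\,dH=U(\langle\lambda,\lambda\rangle).
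\]
It satisfies $U(0)=1$, $U'(0)<0$, $|U(z)|<1$ for $z>0$, and $U(z)\to0$ as $z\to+\infty$. Fix $z_0>0$ such that $U>0$ and $U'<0$ on $[-z_0,z_0]$, and put $\theta=\sup_{z\ge z_0}|U(z)|<1$. For $\epsilon>0$ let
\[
u(\lambda)=U(\epsilon^2\langle\lambda,\lambda\rangle)\in\cP_\epsilon .
\]
We call $u$ \emph{adapted to $E$} if $\epsilon^2(E+\|\rho\|^2)<z_0$ and $u\ge(1+\theta)/2$ on $\Lambda(E)$. This holds for all small $\epsilon$. In that case
\begin{equation}\label{eq:separate}
|u(\lambda)-u(\lambda')|\asymp_\epsilon\min\big(1,|E(\lambda)-E(\lambda')|\big)
\qquad(\lambda\in\Lambda(E),\ \lambda'\in\Lambda).
\end{equation}
Indeed, if $\epsilon^2\langle\lambda',\lambda'\rangle\le z_0$ this is the mean value theorem, and otherwise both sides are $\asymp_\epsilon1$.

\subsection{Counting eigenfunctions}
For bi-$K$-invariant $k\in C_c^\infty(G)$, the operator $\varrho(k)$ has kernel
\begin{equation}\label{eq:pretrace}
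\cK_k(x,y)=\sum_{\gamma\in\Gamma}k(x^{-1}\gamma y)=\sum_j\widehat k(\lambda_j)\psi_j(x)\overline{\psi_j(y)},
\end{equation}
the last sum converging absolutely and uniformly. If $\gamma$ and $\gamma_0$ both contribute to the first sum, then $x^{-1}\gamma\gamma_0^{-1}x$ lies in a compact set depending only on $k$. Lemma \ref{lem:count} therefore gives
\begin{equation}\label{eq:kernelbound}
|\cK_k(x,y)|\ll_k\nu(x).
\end{equation}

\begin{lemma}\label{lem:weyl}
For every $E$ we have $\sum_{E_j\le E}|\psi_j(x)|^2\ll\nu(x)$. There is $E_0>\|\rho\|^2$, depending only on $G$, such that $\sum_{E_j\le E_0}|\psi_j(x)|^2\gg\nu(x)$.
\end{lemma}

\begin{proof}
For the upper bound, apply \eqref{eq:pretrace} and \eqref{eq:kernelbound} with $\widehat k=u^2$, where $u$ is adapted to $E$.

For the lower bound, let $k_0\ge0$ be a smooth compactly supported function of $|g|^2$ such that $k=k_0*k_0$ is at least $1$ on $\{|g|\le1\}$. Since $\varrho(k_0)$ is self-adjoint, $0\le\widehat k(\lambda_j)\le\|k\|_1$. Applying \eqref{eq:kernelbound} to the kernel with transform $E(\lambda)\widehat k(\lambda)$ gives $\sum_jE_j\widehat k(\lambda_j)|\psi_j(x)|^2\le C_0\nu(x)$. Hence, for $E_0\ge2C_0$,
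\[
\nu(x)\le\cK_k(x,x)\le\|k\|_1\sum_{E_j\le E_0}|\psi_j(x)|^2+\tfrac12\nu(x).\qedhere
\]
\end{proof}

The next lemma is the half of the limit multiplicity theorem that needs no uniform discreteness. Its proof is the usual approximation argument, as in \cite[\S6]{Pet}.

\begin{lemma}\label{lem:lower}
Let $\Omega$ be as in Theorem \ref{thm:main}. There are $c,R>0$, depending only on $G$ and $\Omega$, such that $N(\Omega,\Gamma)\ge c\vol(Y\smallsetminus Y_{\le R})$.
\end{lemma}

\begin{proof}
If $\bar\lambda=w\lambda$ and $\Re\lambda$ is regular, then $w=1$ and $\lambda$ is real. So $\Omega$ contains a neighborhood in $\Lambda$ of some regular point of $\ga^*$. Fix $u$ as in Section \ref{sec:cutoff}, non-zero at that point. We can then choose $\phi\in C_c(\Lambda/W)$ with $0\le u^2\phi\le\mathbf 1_\Omega$ and $\int u^2\phi\,d\mu>0$.

The algebra $\cP$ contains $P(\lambda)U(\epsilon^2\langle\lambda,\lambda\rangle)$ for every real invariant polynomial $P$ and every $\epsilon>0$. It therefore separates the points of $\Lambda/W$ and has no common zero. By Stone--Weierstrass it is dense in $C_0(\Lambda/W,\R)$. Take $f\in\cP$ within $\delta$ of $\phi$, and let $\widehat k=u^2(f-\delta)$. Then $\widehat k\le\mathbf 1_\Omega$ on $\Lambda$, and $k(e)=\int\widehat k\,d\mu>0$ if $\delta$ is small. Suppose $k$ is supported in $\{|g|\le 2R\}$. For $x\notin Y_{\le R}$, formula \eqref{eq:pretrace} gives $\sum_{\lambda_j\in\Omega}|\psi_j(x)|^2\ge k(e)$. Now integrate over $x$.
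\end{proof}

\subsection{Spectral gap}
We use two known theorems about a non-compact connected simple Lie group $G$ with finite center. A unitary representation is \emph{tempered} if it is weakly contained in the regular representation.
\begin{enumerate}
\item[(a)] If a unitary representation $\sigma$ has no almost invariant vectors, then $\sigma^{\otimes N}$ is tempered for all large $N$. See \cite{Cow79} and \cite[Ch.~5]{GN}.
\item[(b)] If $\sigma$ is tempered, then $\|\sigma(\Psi)\|\ll\|\Psi\|_{4/3}$ for $\Psi\in C_c(G)$. This is a case of the Kunze--Stein phenomenon \cite{Cow78}.
\end{enumerate}
They combine, as in \cite{Nev}, to give the following.

\begin{lemma}\label{lem:gap}
Let $G$ be simple and $\eta>0$. There is $p=p(G,\eta)>1$ such that $\|\pi(\Psi)\|\ll_\eta\|\Psi\|_p$ for all $\eta$-gapped $\pi$ and all $\Psi\in C_c(G)$.
\end{lemma}

\begin{proof}
We first show that there is one $N$ for which all the $\pi^{\otimes N}$ are tempered. Otherwise, choose for each $N$ an $\eta$-gapped $\pi_N$ with $\pi_N^{\otimes N}$ not tempered. The heat kernel of $X$ at time one is a bi-$K$-invariant probability density, and it acts on $\bigoplus_N\pi_N$ with norm at most $e^{-\eta}$. This sum therefore has no almost invariant vectors, which contradicts (a).

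By (b) and duality, matrix coefficients of unit vectors in $\pi^{\otimes N}$ are bounded in $L^4(G)$. Those of $\pi$ are then bounded in $L^{4N}(G)$. The lemma follows from H\"older's inequality, with $p$ conjugate to $4N$.
\end{proof}

\section{Spectral estimate}\label{sec:spectral}

In this section $G$ is simple. We construct the majorants of the spectral cells. The construction treats regular, singular and non-tempered parameters alike.

\begin{proposition}\label{prop:cells}
Let $G$ be simple of rank $r$, and let $E,\beta>0$. For each odd integer $D\ge1$ there are a set $I\subset\Z^r\cap[-D,D]^r$, a $W$-invariant map $\bm=(\bm_1,\dots,\bm_r):\Lambda(E)\to I$, and functions $f_m=\widehat{k_m}\in\cP_{\beta D}$ indexed by $m\in I$, such that:
\begin{enumerate}
\item\label{c:major} each $f_m$ is the square of an element of $\cP$, and $f_{\bm(\lambda)}(\lambda)\ge1$ for $\lambda\in\Lambda(E)$;
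\item\label{c:energy} $1+|\bm_1(\lambda)-\bm_1(\lambda')|\asymp1+D|E(\lambda)-E(\lambda')|$ for $\lambda,\lambda'\in\Lambda(E)$;
\item\label{c:sum} $\|\sum_{m\in I}k_m\|_2\ll1$;
\item\label{c:Lq} $\|k_m\|_q\ll_qD^{-r}$ for all $m\in I$ and $q>2$.
\end{enumerate}
The implied constants may depend on $\beta$, but not on $D$ or $m$.
\end{proposition}

\subsection{Construction of the majorants}
By Chevalley's theorem, the $W$-invariant polynomials on $\ga^*$ have real homogeneous generators $p_1,\dots,p_r$, and we may take $p_1=\langle\lambda,\lambda\rangle$. They separate $W$-orbits, and their Jacobian is a non-zero multiple of $\prod_{\alpha\in\Phi^+_{\rm red}}\langle\lambda,\alpha\rangle$; see \cite[\S\S3.5, 3.13]{Hum}. Fix $u$ adapted to $E$, with $4r^2\epsilon\le\beta$, and set
\[
F=(F_1,\dots,F_r)=c_0\,(u,\,up_2,\,\dots,\,up_r).
\]
Each $F_l$ lies in $\cP_\epsilon$, so it is real and bounded on $\Lambda$. We choose $c_0>0$ so that $|F_l|\le1/2$ on $\Lambda$. Let $\bm_l(\lambda)$ be the integer obtained by rounding $DF_l(\lambda)$ towards zero, and let $I=\bm(\Lambda(E))$.

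We localize with a polynomial of Fej\'er--Jackson type. Since $D$ is odd,
\[
Q(x)=\frac{2\sin(D\arcsin x)}{Dx}
\]
is a real even polynomial of degree $D-1$. It satisfies
\begin{equation}\label{eq:Q}
|Q(x)|\le\frac4{1+D|x|}\quad(|x|\le1),\qquad Q(x)\ge1\quad(|x|\le1/D).
\end{equation}
The first bound follows from $|\sin Dt|\le\min(1,D|\sin t|)$. For the second, note that $Dx\le D\arcsin x\le\pi/2$ when $0\le x\le1/D$, so that $Q(x)\ge4/\pi$. We define
\[
f_m=\Big(2u\prod_{l=1}^rQ(F_l-m_l/D)^r\Big)^2\qquad(m\in I).
\]

\subsection{Proof of Proposition \ref{prop:cells}}
The function $f_m$ is $u^2$ times a polynomial of degree at most $2r^2D$ in the $F_l$. It therefore lies in $\cP_{(2+2r^2D)\epsilon}\subset\cP_{\beta D}$. Property \eqref{c:major} follows from \eqref{eq:Q}, because $u\ge1/2$ on $\Lambda(E)$. Property \eqref{c:energy} follows from \eqref{eq:separate}. On $\Lambda$ we have $|F_l-m_l/D|\le1$, so \eqref{eq:Q} also gives
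\begin{equation}\label{eq:fm}
0\le f_m\ll u^2\prod_{l=1}^r(1+|DF_l-m_l|)^{-2r}.
\end{equation}
Summing over $m$ we get $\sum_mf_m\ll u^2$, and \eqref{c:sum} follows from \eqref{eq:inversion}.

By \eqref{eq:Lq}, property \eqref{c:Lq} is reduced to the bound $\int_{\ga^*}f_m\,d\mu\ll D^{-r}$. We split this integral along the ball $B=\{\lambda\in\ga^*:\epsilon^2\|\lambda\|^2\le z_0\}$.

Outside $B$ we have $F_1\le c_0\theta$, whereas $m_1\ge Dc_0(1+\theta)/2-1$ for $m\in I$. Thus $1+|DF_1-m_1|\gg D$, and \eqref{eq:fm} gives $f_m\ll D^{-2r}u^2$. This region contributes $O(D^{-2r})$.

To treat $B$, put $V(y)=U(\epsilon^2y)$. Then $F/c_0$ is the composite of $(p_1,\dots,p_r)$ with the map
\[
y\longmapsto\big(V(y_1),\,V(y_1)y_2,\,\dots,\,V(y_1)y_r\big).
\]
On the slab $0\le\epsilon^2y_1\le z_0$ this map is injective, and its Jacobian $V'(y_1)V(y_1)^{r-1}$ is bounded away from zero. So $F$ is injective on the intersection of $B$ with each Weyl chamber, and on $B$
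\[
|\det dF(\lambda)|\gg\prod_{\alpha\in\Phi^+_{\rm red}}|\langle\lambda,\alpha\rangle|\gg\frac{d\mu}{d\lambda}.
\]
Changing variables in each chamber, we obtain
\[
\int_Bf_m\,d\mu\ll\int_{\R^r}\prod_{l=1}^r(1+|Dy_l-m_l|)^{-2r}\,dy\ll D^{-r}.
\]
This proves the proposition. \qed

\section{Geometric estimate}\label{sec:geometric}

We now prove Theorem \ref{thm:variance}. Fix $g\in G$. For bi-$K$-invariant $k,k'\in C_c^\infty(G)$ put
\[
\Psi[k,k'](h)=k(g^{-1}h^{-1}g)\,k'(h).
\]
The proof rests on a trace identity involving this function and on bounds for its action in irreducible representations.

\subsection{A trace identity on the thick part}

\begin{lemma}\label{lem:trace}
Suppose that $|g|\le R/2$ and that $k,k'$ are supported in $\{|h|\le R/2\}$. If $b\in L^\infty(\Gamma\backslash G)$ vanishes over $Y_{\le R}$, then
\[
\sum_{j,j'}\widehat k(\lambda_j)\,\widehat{k'}(\lambda_{j'})\,|b_{jj'}|^2=\big\langle\varrho(\Psi[k,k'])b,b\big\rangle .
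\]
\end{lemma}

\begin{proof}
Expand the square and apply \eqref{eq:pretrace} twice. The left-hand side becomes
\[
\int_{\Gamma\backslash G}\int_{\Gamma\backslash G}b(y)\overline{b(x)}\,\cK_k(yg,xg)\,\cK_{k'}(x,y)\,dy\,dx .
\]
Unfolding $\cK_{k'}$ and writing $y=xh$, we get
\[
\int_{\Gamma\backslash G}\int_G b(xh)\overline{b(x)}\,k'(h)\sum_{\gamma\in\Gamma}k(g^{-1}h^{-1}x^{-1}\gamma xg)\,dh\,dx .
\]
In a non-zero term we have $x^{-1}\gamma x=hgzg^{-1}$ with $|h|,|z|\le R/2$, and so $|x^{-1}\gamma x|\le2R$. Since $b(x)\ne0$, this forces $\gamma=e$. The term $\gamma=e$ is the right-hand side.
\end{proof}

\subsection{Operator bounds for a simple factor}

\begin{lemma}\label{lem:local}
Let $G$ be simple, let $k_m$ be as in Proposition \ref{prop:cells}, and put $\Psi_{m,m'}=\Psi[k_m,k_{m'}]$. The following hold for every irreducible unitary representation $\pi$, uniformly in $\pi$, $g$ and $D$.
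\begin{enumerate}
\item\label{l:pos} Each $\pi(\Psi_{m,m'})$ is a non-negative operator.
\item\label{l:sum} We have $\|\sum_{m,m'\in I}\pi(\Psi_{m,m'})\|\ll1$.
\item\label{l:gap} If $\pi$ is $\eta$-gapped, then $\|\pi(\Psi_{m,m'})\|\ll_\eta D^{-2r}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $f_m\ge0$, formula \eqref{eq:inversion} shows that $h\mapsto k_m(g^{-1}h^{-1}g)$ is positive definite. So is its product with $\langle\pi(h)v,v\rangle$, for any vector $v$. This product therefore equals $\langle\sigma(h)\xi,\xi\rangle$ for some unitary representation $\sigma$ and vector $\xi$. As $f_{m'}$ is a square in $\cP$, we have $k_{m'}=k_0*k_0$ with $k_0(h^{-1})=\overline{k_0(h)}$. Hence
\[
\langle\pi(\Psi_{m,m'})v,v\rangle=\langle\sigma(k_{m'})\xi,\xi\rangle=\|\sigma(k_0)\xi\|^2\ge0,
\]
which is \eqref{l:pos}.

Haar measure is invariant under inversion and conjugation, so $\|\Psi[k,k']\|_p\le\|k\|_{2p}\|k'\|_{2p}$ for $p\ge1$. To obtain \eqref{l:sum}, take $p=1$ and $k=k'=\sum_mk_m$, and use Proposition \ref{prop:cells}\eqref{c:sum}. To obtain \eqref{l:gap}, take the exponent $p>1$ of Lemma \ref{lem:gap}, and use Proposition \ref{prop:cells}\eqref{c:Lq} with $q=2p$.
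\end{proof}

\subsection{Proof of Theorem \ref{thm:variance}}
We return to general $G$. Let $\mathcal Z$ be the set of pairs $(j,j')$ occurring in the sum to be bounded, so that $\mathcal Z$ lies on the diagonal in the case of \eqref{eq:diag}.

\subsection*{Removing the thin part}
Write $a=b+c$, where $c$ is the restriction of $a$ to the preimage of $Y_{\le R}$. The functions $\varrho(g)\psi_j$ are orthonormal. Bessel's inequality and Lemma \ref{lem:weyl} thus give
\begin{equation}\label{eq:thinpart}
\sum_{(j,j')\in\mathcal Z}|c_{jj'}|^2\le\sum_{E_{j'}\le E}\|c\,\psi_{j'}\|_2^2\ll\|a\|_\infty^2\cT_Y(R).
\end{equation}

\subsection*{Reduction to an operator norm}
Let $D$ be the largest odd integer not exceeding $R$, so that $D\ge R/3$. Apply Proposition \ref{prop:cells} to each $G_i$ with $\beta=1/(2\ell)$. A parameter $\lambda\in\Lambda$ has components $\lambda^i$, whose Laplace eigenvalues $E(\lambda^i)$ are non-negative with sum $E(\lambda)$. Taking products over the factors, we therefore obtain a set $I\subset\Z^r$, a map $\bm:\Lambda(E)\to I$, and functions $f_m=\widehat{k_m}$ on $\ga_\C^*$. These are non-negative on $\Lambda$, they satisfy $f_{\bm(\lambda)}(\lambda)\ge1$, and $k_m$ is supported in $\{|h|\le R/2\}$. Put
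\[
J=\{(\bm(\lambda_j),\bm(\lambda_{j'})):(j,j')\in\mathcal Z\}\subset\Z^{2r},\qquad
\Psi_J=\sum_{(m,m')\in J}\Psi[k_m,k_{m'}].
\]
By positivity and Lemma \ref{lem:trace},
\begin{equation}\label{eq:thickpart}
\sum_{(j,j')\in\mathcal Z}|b_{jj'}|^2\le\sum_{(m,m')\in J}\sum_{j,j'}f_m(\lambda_j)f_{m'}(\lambda_{j'})|b_{jj'}|^2=\langle\varrho(\Psi_J)b,b\rangle .
\end{equation}

Let $\pi=\bigotimes_i\pi_i$ be irreducible, and write $t=s_\eta(\pi)$. Each $\pi(\Psi[k_m,k_{m'}])$ is a tensor product of operators of the kind treated in Lemma \ref{lem:local}. They are non-negative, so enlarging $J$ to $I\times I$ gives
\begin{equation}\label{eq:trivial}
\|\pi(\Psi_J)\|\ll1,
\end{equation}
with a constant independent of $\eta$.

To improve on this, call a coordinate of $\Z^{2r}$ \emph{free} if it belongs to a factor at which $\pi_i$ is $\eta$-gapped. There are $2t$ free coordinates. Let $M$ be the largest number of elements of $J$ that agree in all the non-free coordinates. At each gapped factor, bound the operator by a scalar using Lemma \ref{lem:local}\eqref{l:gap}. What remains is a sum of non-negative tensor products over the other factors, in which each index occurs at most $M$ times. Completing this sum and using Lemma \ref{lem:local}\eqref{l:sum}, we find
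\begin{equation}\label{eq:fibre}
\|\pi(\Psi_J)\|\ll_\eta MD^{-2t}.
\end{equation}

\subsection*{Counting cells}
In the case of \eqref{eq:diag}, every element of $J$ has $m=m'$. Thus $M\ll D^t$, and \eqref{eq:fibre} gives $\|\pi(\Psi_J)\|\ll_\eta D^{-s}$ whenever $t\ge s$.

In the case of \eqref{eq:offdiag} we set $s=1$ and claim the same bound. Suppose $t\ge1$, and choose a gapped factor $G_i$. Consider two elements of $J$, coming from pairs of parameters $(\lambda,\lambda')$ and $(\xi,\xi')$. Assume that they agree in every coordinate except possibly the first coordinate of the $G_i$-component of $m$. By Proposition \ref{prop:cells}\eqref{c:energy},
\[
E(\lambda')-E(\xi')\ll D^{-1},\qquad E(\lambda^{i'})-E(\xi^{i'})\ll D^{-1}\quad(i'\ne i).
\]
Both $E(\lambda)-E(\lambda')$ and $E(\xi)-E(\xi')$ are within $1/R$ of $\omega$, so also $E(\lambda^i)-E(\xi^i)\ll D^{-1}$. By Proposition \ref{prop:cells}\eqref{c:energy} again, the remaining coordinates differ by $O(1)$. Hence $M\ll D^{2t-1}$, and the claim follows from \eqref{eq:fibre}.

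\subsection*{Conclusion}
Decompose $L^2(\Gamma\backslash G)$ into irreducibles. Use the bound just proved when $s_\eta(\pi)\ge s$, and \eqref{eq:trivial} otherwise. In both cases this gives
\[
\langle\varrho(\Psi_J)b,b\rangle\le C_\eta R^{-s}\|b\|_2^2+C\|\Pi_{\eta,s}b\|_2^2 .
\]
We have $\|b\|_2\le\|a\|_2$. Since $\nu\ge1$, we also have $\|\Pi_{\eta,s}b\|_2^2\le2\|\Pi_{\eta,s}a\|_2^2+2\|a\|_\infty^2\cT_Y(R)$. The theorem now follows from \eqref{eq:thinpart} and \eqref{eq:thickpart}. \qed

\section{Bounding the thin part}\label{sec:thin}

This section proves Theorem \ref{thm:thin}. We assume throughout that $\dim X\ge4$.

\subsection{A growth bound in rank one}
Let $G$ have rank one, with positive roots $\alpha$ and possibly $2\alpha$. Their multiplicities satisfy $m_\alpha\ge1$ and $m_\alpha+m_{2\alpha}=\dim X-1$. We rescale the metric so that $\alpha$ has norm one. By Lemma \ref{lem:count} this changes $\nu$ by a bounded factor. The volume entropy of $X$ is then $\delta_X=m_\alpha+2m_{2\alpha}$.

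The hypothesis on the dimension enters through the inequality
\begin{equation}\label{eq:rank}
{\rm rank}(\g_\C)\le\dim X-2 .
\end{equation}
Indeed, for $\mathfrak{so}(d,1)$ with $d\ge4$, for $\mathfrak{su}(d,1)$ and $\mathfrak{sp}(d,1)$ with $d\ge2$, and for $\mathfrak f_{4(-20)}$, the pairs $({\rm rank}(\g_\C),\dim X)$ are $(\lfloor\frac{d+1}2\rfloor,d)$, $(d,2d)$, $(d+1,4d)$ and $(4,16)$.

Fix $\epsilon_0>0$ below the Margulis constant of $X$. For a discrete subgroup $H<G$ and $x\in X$, put $\nu_H(x)=\#\{\gamma\in H:d(x,\gamma x)<\epsilon_0\}$. The next lemma says that this count varies more slowly than volume grows.

\begin{lemma}\label{lem:growth}
Let $H<G$ be a discrete abelian group of $\Ad$-semisimple elements. Then, uniformly in $H$,
\[
\nu_H(x)\ll e^{(\delta_X-1)d(x,y)}\,\nu_H(y)\qquad(x,y\in X).
\]
\end{lemma}

\begin{proof}
After conjugating $H$, we may assume that $x=K$ and $y=e^ZK$, where $Z\in\mathfrak p$ has norm $t=d(x,y)$. Give $\g$ the inner product defined by the Cartan involution. Fix an open ball $\mathcal B\subset\g$ about $0$ on which $\exp$ is injective and $\ad V$ is given by the power series for $\log\Ad(e^V)$. Let $S=\{V\in\mathcal B:e^V\in H\}$. By Lemma \ref{lem:count}, $\nu_H(x)\ll\#S$.

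The operators $\ad V$, for $V\in S$, are power series in commuting semisimple operators. So $S$ spans an abelian subalgebra $\mathfrak b$ consisting of semisimple elements. Its complexification lies in a Cartan subalgebra, and \eqref{eq:rank} gives $\dim\mathfrak b\le\dim X-2$.

The largest $\dim X-1$ singular values of $\Ad(e^{-Z})$ are $e^{2t}$, repeated $m_{2\alpha}$ times, and $e^t$, repeated $m_\alpha$ times. The product of the largest $\dim X-2$ is therefore $e^{(\delta_X-1)t}$. Singular values do not increase on restriction to a subspace. Hence the ellipsoid $\Ad(e^{-Z})(\mathcal B\cap\mathfrak b)$ can be covered by $O(e^{(\delta_X-1)t})$ sets of diameter less than the radius of $\mathcal B$.

One of these sets contains $\Ad(e^{-Z})S'$ for some $S'\subset S$ with $\#S'\gg e^{-(\delta_X-1)t}\#S$. Fix $V_0\in S'$. The elements $e^{V-V_0}=e^Ve^{-V_0}$, for $V\in S'$, are distinct and lie in $H$, and $e^{-Z}e^{V-V_0}e^Z\in\exp\mathcal B$. Lemma \ref{lem:count}, applied to $e^{-Z}He^Z$, now gives $\#S'\ll\nu_H(y)$.
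\end{proof}

\subsection{Proof of Theorem \ref{thm:thin} in rank one}
We recall the thick-thin decomposition \cite[\S10]{BGS}. Every non-trivial element of $\Gamma$ is hyperbolic and lies in a unique maximal cyclic subgroup $H$, the stabilizer of its axis. Put $T_H=\{x:\nu_H(x)>1\}$. By the Margulis lemma, $\nu_\Gamma=\nu_H$ on $T_H$, and the subset of $Y$ where $\nu_\Gamma>1$ is the disjoint union of the tubes $H\backslash T_H$, with $H$ taken up to conjugacy. Also $\nu\ll\nu_\Gamma$, by Lemma \ref{lem:count}.

Fix $p>1$ with $p(\delta_X-1)<\delta_X$. It suffices to prove that, uniformly in $H$,
\begin{equation}\label{eq:tube}
\int_{H\backslash T_H}\nu_H^p\ll\vol(H\backslash T_H).
\end{equation}

We use polar coordinates $x_t=\exp(t\xi)$ about the axis, where $\xi$ is a unit normal vector and $t>0$. Write the volume element as $J_\xi(t)\,dt\,d\xi$. Let $e_0$ be the unit tangent to the axis, and let $A$ be the positive square root of minus the curvature operator on $\xi^\perp$. It has eigenvalues $1$ and $2$, with multiplicities $m_\alpha$ and $m_{2\alpha}$. In a parallel frame, the Jacobi fields of these coordinates are $\cosh(tA)e_0$ and $A^{-1}\sinh(tA)w$ for $w\perp e_0,\xi$. Therefore
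\[
J_\xi(t)=\det\big(A^{-1}\sinh(tA)\big)\,\langle A\coth(tA)e_0,e_0\rangle .
\]
In particular $J_\xi(t)\ll e^{\delta_Xt}$ for $t>0$, and $J_\xi(t)\asymp e^{\delta_Xt}$ for $t\ge1$.

For $\gamma\ne e$ in $H$, the function $t\mapsto d(x_t,\gamma x_t)$ is convex, minimal at $0$, and unbounded. Only finitely many $\gamma\in H$ have translation length below $\epsilon_0$. So the ray meets $T_H$ in a bounded interval $[0,t_0)$, and $\nu_H(x_{t_0})=1$. Lemma \ref{lem:growth} gives $\nu_H(x_t)\ll e^{(\delta_X-1)(t_0-t)}$ on this interval. If $t_0\le2$, then $\nu_H\ll1$ there. If $t_0>2$, then by the choice of $p$
\[
\int_0^{t_0}\nu_H(x_t)^pJ_\xi(t)\,dt\ll\int_0^{t_0}e^{p(\delta_X-1)(t_0-t)+\delta_Xt}\,dt\ll e^{\delta_Xt_0}\ll\int_{t_0-1}^{t_0}J_\xi(t)\,dt .
\]
In either case $\int_0^{t_0}\nu_H^pJ_\xi\ll\int_0^{t_0}J_\xi$. Integrating over $\xi$ modulo $H$ proves \eqref{eq:tube}. \qed

\subsection{Proof of Theorem \ref{thm:thin} in higher rank}
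By Margulis's theorem $\Gamma$ is arithmetic. Let $d$ be the degree of its adjoint trace field. We quote two estimates, valid for all irreducible torsion free cocompact arithmetic lattices, with $c>0$ and implied constants depending only on $G$:
\[
{\rm InjRad}(Y)\gg(\log2d)^{-3},\qquad \vol Y_{\le1}\ll e^{-cd}\vol Y .
\]
The first is the standard consequence of Dobrowolski's bound \cite{Dob} for the Mahler measure; see \cite[\S2]{FHR1}. The second is contained in the thin part theorem of Fr\k{a}czyk--Hurtado--Raimbault \cite{FHR2}, which first appeared in the original version of \cite{FHR1}.

By packing balls, the first estimate gives $\nu\ll(\log2d)^{3\dim X}$. Since $\nu=1$ outside $Y_{\le1}$, the second then gives
\[
\int_Y\nu^2\ll\big(1+(\log2d)^{6\dim X}e^{-cd}\big)\vol Y\ll\vol Y .
\]
So the theorem holds with $p=2$. \qed

\section{Proofs of the main results}\label{sec:proofs}

In this section $g=e$ and $V_n=\vol Y_n$.

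\subsection{Conditions (C) and (N) imply quantum mixing}
Let $a_n\in L^\infty(Y_n)$ be uniformly bounded with mean zero. Let $P_\zeta$ be the projection of $L^2(Y_n)$ onto the Laplace eigenvalues in $[0,\zeta]$. We claim that
\begin{equation}\label{eq:low}
\lim_{\zeta\to0}\limsup_{n\to\infty}V_n^{-1}\|P_\zeta a_n\|_2^2=0 .
\end{equation}
If not, there are $\zeta_n\to0$ such that $\|P_{\zeta_n}a_n\|_2^2\gg V_n$ along a subsequence. Put $b_n=e^{-\Delta/\zeta_n}a_n$ along this subsequence, where $\Delta\ge0$ is the Laplacian, and $b_n=0$ otherwise. The $b_n$ are smooth and uniformly bounded, they have mean zero, and $\|\nabla b_n\|_2^2\le\zeta_n\|a_n\|_2^2=o(V_n)$. But $\|b_n\|_2^2\ge e^{-2}\|P_{\zeta_n}a_n\|_2^2\gg V_n$ along the subsequence, contradicting (C).

If $s_\eta(\pi)=0$, the spherical vector of $\pi$ has Laplace eigenvalue less than $\ell\eta$. Thus $\|\Pi_{\eta,1}a_n\|_2\le\|P_{\ell\eta}a_n\|_2$. Apply \eqref{eq:offdiag} with $R=1/\delta$ and use (N). The upper limit in \eqref{eq:QM} is then at most
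\[
C_\eta\,\delta\,\sup_n\|a_n\|_\infty^2+C\limsup_{n\to\infty}V_n^{-1}\|P_{\ell\eta}a_n\|_2^2 .
\]
Letting $\delta\to0$ and then $\eta\to0$, we obtain \eqref{eq:QM} from \eqref{eq:low}.

\subsection{Quantum mixing implies (N)}\label{sec:necessaryN}
Fix $R\ge1$ and let $a_n$ be the indicator function of $(Y_n)_{\le R}$. Benjamini--Schramm convergence gives $\langle a_n\rangle\to0$. In this paragraph $j$ runs over the indices with $E_j\le E_0$, where $E_0$ is as in Lemma \ref{lem:weyl}. Let $N_n$ be their number, and put $t_j=\langle a_n\psi_j,\psi_j\rangle$. Quantum mixing implies
\begin{equation}\label{eq:weakQE}
\sum_j|t_j-\langle a_n\rangle|^2=o(N_n+V_n),
\end{equation}
and we use nothing more. By Cauchy--Schwarz, $\sum_jt_j=o(N_n+V_n)$. Since $\nu=1$ outside $(Y_n)_{\le R}$, the upper bound in Lemma \ref{lem:weyl} gives $\sum_j(1-t_j)\ll V_n$. Adding these two estimates shows that $N_n\ll V_n$. The lower bound in Lemma \ref{lem:weyl} now gives $\cT_{Y_n}(R)\ll\sum_jt_j=o(V_n)$.

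\subsection{Quantum mixing implies (C)}
Let $a_n$ be as in (C), and put $b=a_n-\langle a_n\rangle$. Take $\widehat k=u$, with $u$ adapted to $E_0$. The commutator of $\varrho(k)$ with multiplication by $b$ has kernel $\cK_k(x,y)(b(y)-b(x))$. We compute its Hilbert--Schmidt norm, bounding one factor $\cK_k$ by \eqref{eq:kernelbound} and unfolding the other. With \eqref{eq:grad}, this gives
\begin{align*}
\sum_{j,j'}|u(\lambda_j)-u(\lambda_{j'})|^2|b_{jj'}|^2
&\ll\int_{\Gamma_n\backslash G}\nu(x)\int_G|k(h)|\,|b(xh)-b(x)|^2\,dh\,dx\\
&\ll\|\nabla b\|_2^2+\|b\|_\infty^2\cT_{Y_n}(1).
\end{align*}
The right-hand side is $o(V_n)$, because (N) has just been proved.

Fix $0<\delta<1$. By \eqref{eq:separate}, the sum of $|b_{jj'}|^2$ over the pairs with $E_j\le E_0$ and $|E_j-E_{j'}|>\delta$ is $o(V_n)$. Lemma \ref{lem:weyl} and Parseval's identity then give
\[
\|b\|_2^2\ll\sum_{E_j\le E_0}\|b\psi_j\|_2^2\le\sum_{\substack{E_j,E_{j'}\le E_0+1\\|E_j-E_{j'}|\le\delta}}|b_{jj'}|^2+o(V_n),
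\]
with an implied constant independent of $\delta$. Divide by $V_n$, let $n\to\infty$, and then let $\delta\to0$. By \eqref{eq:QM} we get $\|b\|_2^2=o(V_n)$. This completes the proof of the equivalence in Theorem \ref{thm:iff}.

\subsection{Proof of Theorem \ref{thm:main}}
Hypothesis \eqref{h:gap} gives $\|a-\langle a\rangle\|_2\ll\|\nabla a\|_2$ uniformly in $n$, and hence (C). If the sequence is uniformly discrete, then $\nu$ is bounded by Lemma \ref{lem:count}, and (N) follows from Benjamini--Schramm convergence. In the other case of \eqref{h:thin}, Theorem \ref{thm:thin} and H\"older's inequality give
\[
\frac{\cT_{Y_n}(R)}{V_n}\ll\Big(\frac{\vol((Y_n)_{\le R})}{V_n}\Big)^{1-1/p}\longrightarrow0 .
\]
This proves the last assertion of Theorem \ref{thm:iff}, so the sequence is quantum mixing.

Choose $E$ with $\Omega\cap\Lambda\subset\Lambda(E)$. Apply \eqref{eq:QM} to $a_n-\langle a_n\rangle$ with $\omega=0$, and keep only the diagonal terms. This shows that the sum in \eqref{eq:QE} is $o(V_n)$. By Lemma \ref{lem:lower}, $N(\Omega,\Gamma_n)\gg V_n$ for large $n$, and the theorem follows. \qed

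\subsection{Proof of Corollary \ref{cor:simple}}
Here $\dim X\ge4$ and every lattice is irreducible. Property (T) and \eqref{eq:grad} give $\eta>0$ such that no $Y_n$ has an eigenvalue in $(0,\eta)$. By \cite[Theorem 1.5]{ABB}, the quotients of $X$ by any sequence of pairwise non-conjugate lattices in $G$ Benjamini--Schramm converge to $X$. Since $V_n\to\infty$, each conjugacy class occurs finitely often among the $\Gamma_n$. So Theorem \ref{thm:main} applies.

For congruence subgroups of a fixed cocompact arithmetic lattice, \cite[Theorem 1.12]{ABB} provides $c,\kappa>0$ such that $\vol((Y_n)_{\le R})\ll e^{cR}V_n^{1-\kappa}$ for $R\ge1$. In this case $\nu$ is bounded. Apply \eqref{eq:diag} to $a_n-\langle a_n\rangle$, with $s=r$ and $R=\frac{\kappa}{2c}\log V_n$. The middle term vanishes, and the other two are $O(V_n(\log V_n)^{-r})$. We conclude by Lemma \ref{lem:lower}. \qed

\begin{remark}
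Standard degenerations show that hypothesis \eqref{h:thin} cannot be omitted when $X$ is $\mathbb H^2$ or $\mathbb H^3$. Let $M_n$ be the cusped quotient by the principal congruence subgroup of level $3^n$ in ${\rm PSL}_2(\Z)$ or ${\rm PSL}_2(\Z[\sqrt{-1}])$. These manifolds Benjamini--Schramm converge to $X$ and have a uniform spectral gap. Each $M_n$ is a geometric limit of closed manifolds, obtained by joining the cusps in pairs through short geodesics or by Dehn filling. The volumes converge, and the gap persists \cite{CC}.

The integral of $\nu$ over a cusp diverges. By Fatou's lemma, sufficiently close approximations $Y_n$ to $M_n$ therefore have $\cT_{Y_n}(1)\ge V_n$, while they still converge to $X$ and satisfy \eqref{h:gap}. By Section \ref{sec:necessaryN}, the estimate \eqref{eq:weakQE} fails for this sequence with $R=1$. Hence \eqref{eq:QE} fails for $\Omega=\Lambda(E_0)$.
\end{remark}

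\end{document}
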